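\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Solvability criteria for degenerate Monge--Amp\`ere equations]
{Solvability Criteria for Degenerate Monge--Amp\`ere Equations via Simplices and Macbeath Regions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J96, 35P30, 35J70, 31C45, 52A20}
\keywords{Degenerate Monge--Amp\`ere equation, Wolff potential, Macbeath region, Hardy inequality, Comparison principle}

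\begin{abstract}
On every bounded convex domain in $\R^n$ and for every real $p<n$, we determine the Borel measures $\nu$ for which $\det D^2u=|u|^p\nu$ has a nonzero convex solution vanishing continuously on the boundary, and we prove that this solution is unique. The criterion is the boundary decay of an affine potential of Wolff type, which is pointwise comparable to $|u|$ when $p=0$. A solution of finite energy exists exactly when one explicit integral, involving the masses of the Macbeath regions of the domain, converges. For $p\ge n$, the same masses characterize the Poincar\'e inequality and the vanishing mass condition, and they give solutions beyond that condition. These results sharpen theorems of L\^e, Lu--Zeriahi and Gu.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

This paper asks how singular a measure can be near the boundary of a convex domain before the associated degenerate Monge--Amp\`ere equations cease to be solvable.

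\medskip
Throughout, $\Omega\subset\R^n$ $(n\ge1)$ is a bounded convex domain, $\rho=\dist(\cdot,\p\Omega)$, and $\nu$ is a nonzero locally finite Borel measure on $\Omega$. For $p\in\R$, we look for a nonzero convex function $u\in C(\overline\Omega)$ such that
\begin{equation}\label{eq}
\mu_u=\lambda|u|^p\nu\quad\text{in }\Omega,\qquad u=0\quad\text{on }\p\Omega.
\end{equation}
Here $\mu_u(S)=|\p u(S)|$ is the Monge--Amp\`ere measure of $u$. For $p\neq n$ we scale $u$ so that $\lambda=1$. For $p=n$, the eigenvalue $\lambda>0$ is a second unknown.

\subsection{Case of Lebesgue measure}
On smooth uniformly convex domains, the eigenvalue problem was solved by Lions \cite{Ls}. Tso \cite{Tso} gave a variational treatment of all $p>0$, with uniqueness for $p<n$. L\^e \cite{L18} extended these results to all bounded convex domains. Uniqueness for $p>n$ was recently proved by Zhou \cite{Z}.

\subsection{Case of general Borel measure}
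Lu and Zeriahi \cite{LZ} treated $p=0$ and $p=n$ by pluripotential theory. Using real methods, L\^e \cite[Theorem 1.1]{L} showed that \eqref{eq} is solvable if
\begin{equation}\label{old}
\int_\Omega\rho\,d\nu<\infty\quad(0\le p\le n),\qquad
\int_\Omega\rho^{\frac{p+1}{n+1}}\,d\nu<\infty\quad(-1<p<0\ \text{ or }\ p>n).
\end{equation}
For $p=n$, he needs only the vanishing mass condition \eqref{vm} below, which is tested on all functions of bounded energy.

For $0<p<n$, Gu \cite{Gu} proved under \eqref{old} that there is at most one solution of finite energy, and asked whether the energy assumption can be removed. For $\nu=\rho^{-a}dx$ with $0\le a<2$ and $p>0$, he found the threshold for finite energy on domains with a flat boundary part, and he proved that the eigenvalue is unique. He also showed that uniqueness can fail for general measures when $p>n$.

The case $p=0$ is an analytic form of Schneider's Minkowski problem for convex sets asymptotic to a cone in $\R^{n+1}$; see \cite{Sch}. Semenov and Zhao \cite{SZ} solved that problem for planar cones, which is $n=1$ here, and obtained partial results in higher dimensions. To our knowledge, no necessary and sufficient condition in terms of $\nu$ alone was known for $n\ge2$, even for $p=0$ on a disk.

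\subsection{Simplices and Macbeath regions}
The Monge--Amp\`ere operator respects affine changes of variables, while $\rho$ does not. We replace $\rho$ by two affine objects.

A \emph{simplex} $T$ is a list of vertices $x_0,\dots,x_n\in\Omega$, not necessarily distinct, which we also identify with its convex hull. Let $b_T$ be the average of the vertices, and let $\frac12T$ be the image of $T$ under the homothety with center $b_T$ and ratio $\frac12$. Put
\[
g_\nu(T)=\big(|T|\,\nu(\tfrac12T)\big)^{1/n}.
\]
A \emph{tree} of depth $N$ rooted at $x$ is a family of simplices $T_I$, indexed by the words $I$ of length $0\le|I|<N$ in the letters $0,\dots,n$, such that $b_{T_\emptyset}=x$ and $b_{T_{Ii}}$ is the $i$-th vertex of $T_I$.

\begin{defn}[Affine Wolff potential]
For $x\in\Omega$, let
\[
W_\nu(x)=\sup\sum_I(n+1)^{-|I|}g_\nu(T_I)\in[0,\infty],
\]
where the supremum is over all trees of finite depth rooted at $x$.
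\end{defn}

The \emph{Macbeath region} \cite{Mac} of $x\in\Omega$ and its volume are
\[
M(x)=\{x+z:\ x\pm2z\in\Omega\},\qquad V(x)=|M(x)|.
\]
We measure the local size of $\nu$ by
\[
\theta_p(x)=\nu(M(x))\,V(x)^{\frac{p+1}{n+1}}.
\]

Let $\K$ be the set of nonzero convex functions in $C(\overline\Omega)$ that vanish on $\p\Omega$. These functions are negative in $\Omega$. The energy, the energy class and, for $p>-1$, the infimum of the Rayleigh quotient are
\[
E(v)=\int_\Omega|v|\,d\mu_v,\qquad \E=\{v\in\K:E(v)<\infty\},\qquad
\lambda_p[\nu]=\inf_{v\in\E}\frac{E(v)}{\big(\int_\Omega|v|^{p+1}d\nu\big)^{\frac{n+1}{p+1}}}.
\]
For $A,B\in[0,\infty]$, we write $A\simeq B$ if $cB\le A\le CB$ with positive constants that depend only on $n$ and $p$. In particular, they do not depend on $\Omega$ or $\nu$.

\subsection{Main results}
The first theorem settles existence and uniqueness for all $p<n$, both in $\K$ and in $\E$.

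\begin{thm}[Solvability and uniqueness for subcritical equations]\label{A}
Let $-\infty<p<n$.
\begin{enumerate}
\item[(i)] Problem \eqref{eq} has a solution $u\in\K$ if and only if
\begin{equation}\label{W}
W_\nu(x)\to0\quad\text{as }\rho(x)\to0.
\end{equation}
The solution is unique in $\K$, and $\|u\|_\infty^{n-p}\simeq\|W_\nu\|_\infty^n$.
\item[(ii)] If $p=0$ and \eqref{W} holds, then
\[
c(n)W_\nu\le|u|\le C(n)W_\nu\quad\text{in }\Omega.
\]
Moreover, for each convex $\varphi\in C(\overline\Omega)$ there is a unique convex $\tilde u\in C(\overline\Omega)$ with $\mu_{\tilde u}=\nu$ and $\tilde u=\varphi$ on $\p\Omega$. It satisfies $\varphi-\tilde u\le C(n)W_\nu$.
\item[(iii)] Problem \eqref{eq} has a solution $u\in\E$ if and only if
\[
J_p(\nu):=\int_\Omega\theta_p(x)^{\frac{n+1}{n-p}}\,\frac{dx}{V(x)}<\infty.
\]
In this case, $E(u)\simeq J_p(\nu)$.
\item[(iv)] If $p>-1$, then $\lambda_p[\nu]\simeq J_p(\nu)^{-\frac{n-p}{p+1}}$. When $\lambda_p[\nu]>0$, the solution $u$ is a minimizer.
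\end{enumerate}
\end{thm}

Thus the class of measures for which \eqref{eq} is solvable is the same for all $p<n$. The following test for \eqref{W} involves no trees.

\begin{prop}[Dini test]\label{Dini}
Let $\omega(t)=\sup\{\theta_n(x):\rho(x)\le t\}$. If $\int_0^1\omega(t)^{1/n}\,\frac{dt}{t}<\infty$, then \eqref{W} holds. If \eqref{W} holds, then $\omega(t)\to0$ as $t\to0$.
\end{prop}

The Dini condition is sharp (Example \ref{ball}). One might hope for an exact criterion for solvability in $\K$ that is as simple as Theorem \ref{A} (iii). However, Example \ref{unstable} shows that moving atoms by an arbitrarily small fraction of their Macbeath regions can destroy solvability. An exact criterion must therefore detect the position of the mass inside these regions, as $W_\nu$ does.

\medskip
The second theorem concerns $p\ge n$. Put
\[
\Theta_p=\sup_\Omega\theta_p,\qquad\Theta_p^\p=\limsup_{\rho(x)\to0}\theta_p(x).
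\]

\begin{thm}[Poincar\'e inequality, supercritical equations and eigenvalue problem]\label{B}
Let $p\ge n$.
\begin{enumerate}
\item[(i)] We have $\lambda_p[\nu]\simeq\Theta_p^{-\frac{n+1}{p+1}}$. In particular, $\lambda_p[\nu]>0$ if and only if $\theta_p$ is bounded.
\item[(ii)] The vanishing mass condition
\begin{equation}\label{vm}
\lim_{m\to\infty}\ \sup_{v\in\E,\ E(v)\le1}\int_{\{\rho\le1/m\}}|v|^{p+1}d\nu=0
\end{equation}
holds if and only if $\Theta_p^\p=0$.
\item[(iii)] There is $\e_0=\e_0(n,p)>0$ such that, if $\Theta_p^\p<\e_0\Theta_p$, then $\lambda_p[\nu]$ is positive and is attained by a solution $u\in\E$ of \eqref{eq}. If $p=n$, its eigenvalue is $\lambda_n[\nu]$, and every eigenfunction in $\E$ is a multiple of $u$.
\item[(iv)] For every $\nu$,
\[
\lambda_n[\nu]=\sup\{\Lambda\ge0:\ \mu_v\ge\Lambda|v|^n\nu\text{ for some }v\in\K\}.
\]
\item[(v)] If $p=n$ and \eqref{W} holds, then $\Theta_n^\p=0$, and every eigenfunction in $\K$, for any eigenvalue, is a multiple of the function $u$ in (iii).
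\end{enumerate}
\end{thm}

These theorems cover every existence and uniqueness assertion of \cite[Theorem 1.1]{L}. For $p<n$, our conditions are necessary, so they follow from \eqref{old}. For $p\ge n$, each of \eqref{old} and \eqref{vm} gives $\Theta_p^\p=0$. Part (iv) of Theorem \ref{B} was proved in \cite{L} when an eigenfunction of finite energy exists. The uniqueness in part (v) was proved in \cite{Gu} for $\nu=\rho^{-a}dx$ with $0\le a<2$.

The gain is visible already for $\nu=\rho^{-a}dx$ on a ball with $n\ge2$, where we obtain the following ranges of existence (Example \ref{ball}):
\[
\begin{array}{c|c|c}
 &\text{condition \eqref{old}}&\text{this paper}\\ \hline
p\le-1&\text{not covered}&a<n+1\ \text{(also necessary)}\\
-1<p<0&a<1+\frac{p+1}{n+1}&a<n+1\ \text{(also necessary)}\\
0\le p<n&a<2&a<n+1\ \text{(also necessary)}\\
p>n&a<1+\frac{p+1}{n+1}&a<\frac{n+p+2}{2}
\end{array}
\]

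For $p\ge n$, we do not claim a necessary and sufficient condition for solvability itself. Boundedness of $\theta_n$ is not sufficient for solvability in $\E$, by \cite[Example 6.15]{L}. On the other hand, if $\theta_p$ is bounded, then multiplying $\nu$ by a large constant on a compact set of positive mass produces a measure to which Theorem \ref{B} (iii) applies. So $\theta_p$ is bounded exactly when the infimum is positive and attained for some measure comparable to $\nu$.

\subsection{Ingredients of the proofs}
The potential estimate rests on the following fact: up to a dimensional constant, the inequality $\mu_v\ge\nu$ is equivalent to a family of inequalities that are \emph{linear} in $v$. For a simplex $T$ with vertices $x_0,\dots,x_n$, put
\[
\Delta_Tv=\frac1{n+1}\sum_{i=0}^nv(x_i)-v(b_T).
\]

\begin{thm}[Mean value characterization of subsolutions]\label{MV}
Let $v$ be convex in $\Omega$.
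\begin{enumerate}
\item[(i)] If $\mu_v\ge\nu$, then $g_\nu(T)\le C(n)\Delta_Tv$ for every simplex $T$.
\item[(ii)] If $g_\nu(T)\le\Delta_Tv$ for every simplex $T$, then $\mu_v\ge c(n)\nu$.
\end{enumerate}
\end{thm}

The difficulty lies in (ii). No doubling property is assumed, so the usual covering theorems for sections are not available. We regularize $v$ by a logarithmic Laplace transform and average over the ellipsoids defined by its Hessian. The use of this transform in convexity, and the local stability of its Hessian, are taken from Klartag \cite{Kl} and Bubeck--Eldan \cite{BE}.

The model for Theorem \ref{A} (ii) is the Wolff potential estimate of Kilpel\"ainen--Mal\'y \cite{KM} and, for Hessian equations, of Labutin \cite{Lab}. Those estimates use Euclidean balls. Our supremum over trees is a discrete analogue of the stochastic control formula of Gaveau \cite{Gav}. Asymptotic mean value formulas for the Monge--Amp\`ere operator appear in \cite{BCMR}.

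\medskip
Uniqueness comes from the next result, which answers \cite[Question 6.17 (ii)]{L} and the question of Gu mentioned above.

\begin{thm}[Comparison principle for arbitrary measures]\label{CP}
Let $p<n$ and $u\in\K$. Let $v\in C(\overline\Omega)$ be convex and negative in $\Omega$. If $\mu_u\le|u|^p\nu$ and $\mu_v\ge|v|^p\nu$, then $u\ge v$.
\end{thm}

Its proof, and the reduction of Theorem \ref{A} (i) to $p=0$, use concave functions of the unknown. This follows the treatment of sublinear equations by Brezis--Kamin \cite{BK}.

\medskip
The results on the energy class come from an expression for the energy that contains no derivatives.

\begin{thm}[Two-sided affine Hardy inequality]\label{H}
For all $v\in\K$,
\[
c(n)E(v)\le\int_\Omega\frac{|v|^{n+1}}{V^2}\,dx\le C(n)E(v),\qquad\text{and}\qquad |v|^{n+1}\le C(n)E(v)V\quad\text{in }\Omega.
\]
\end{thm}

The upper bound for the integral is related to the Poincar\'e-type inequality in \cite[Proposition 6.7]{L}. Our proof combines the level set method of Maz'ya \cite{Maz} with the universal barrier of Nesterov--Nemirovskii \cite{NN}. The resulting conditions on $\theta_p$ parallel the Carleson measure conditions for Bergman spaces; see Luecking \cite{Lue}. The equivalence between solvability with finite energy and a functional inequality goes back to Cegrell \cite{Ceg} in the complex case.

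\medskip
\noindent{\bf Notation.} Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$ and $p$. We put $\nu_m=\chi_{\{\rho>1/m\}}\nu$, with $m$ so large that $\nu_m\ne0$. We write $G_x\in\K$ for the function whose graph is the cone over $\p\Omega$ with vertex $(x,-1)$. A \emph{subsolution} is a function $v\in\K$ with $\mu_v\ge|v|^p\nu$.

\medskip
Section \ref{S2} contains the proof of Theorem \ref{MV}. In Section \ref{S3} we prove Theorem \ref{CP} and Theorem \ref{A} (i), (ii). Theorem \ref{H} and Proposition \ref{Dini} are proved in Section \ref{S4}. Section \ref{S5} completes the proofs of the main theorems and gives examples.

\section{Monge--Amp\`ere measures and mean value inequalities}\label{S2}
We first list the results that we use without proof, and then prove Theorem \ref{MV}.

\subsection{Basic facts}
The following facts about convex functions are standard; see \cite[Chapter 2]{F} and \cite[Chapter 3]{Lb}.
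\begin{enumerate}
\item[(F1)] The Monge--Amp\`ere measure is local on open sets, and it is weakly continuous under locally uniform convergence. Also, $\mu_{u+v}\ge\mu_u+\mu_v$.
\item[(F2)] Let $u,v\in C(\overline\Omega)$ be convex and let $O\subset\Omega$ be open. If $\mu_u\le\mu_v$ in $O$ and $u\ge v$ on $\p O$, then $u\ge v$ in $O$.
\item[(F3)] If $\nu(\Omega)<\infty$ and $\varphi\in C(\overline\Omega)$ is convex, there is a unique convex $u\in C(\overline\Omega)$ with $\mu_u=\nu$ and $u=\varphi$ on $\p\Omega$.
\end{enumerate}
Every concave function $U\ge0$ on $\Omega$ satisfies
\begin{equation}\label{conc}
U(x)\ge\frac{\rho(x)}{\diam\Omega}\,U(x')\qquad(x,x'\in\Omega).
\end{equation}
Hence an increasing limit of such functions is either identically infinite, or bounded and concave.

The next theorem is needed only for Theorem \ref{A} (iv) and Theorem \ref{B} (iii)--(v). Its parts are, in order, Theorem 6.1, Proposition 6.7, Theorem 6.14 and Theorem 1.9 of \cite{L}, in the cases that we use.

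\begin{thm}[L\^e]\label{Le}
\leavevmode
\begin{enumerate}
\item[(a)] If $p>-1$ and $\nu$ has compact support in $\Omega$, then $\lambda_p[\nu]$ is positive and attained. Each minimizer $v$ satisfies $\mu_v=\lambda|v|^p\nu$ for some $\lambda>0$.
\item[(b)] If $v\in\K$ and $\mu_v\ge\Lambda|v|^n\nu$, then $\Lambda\le\lambda_n[\nu]$.
\item[(c)] If $u\in\E$, $v\in\K$, $\mu_u=\lambda|u|^n\nu$ and $\mu_v=\Lambda|v|^n\nu$ with $\Lambda\ge\lambda$, then $v$ is a multiple of $u$.
\item[(d)] If $v_1,v_2$ are convex and $\mu_{v_i}\ge f_i^n\nu$ with bounded Borel functions $f_i\ge0$, then $\mu_{v_1+v_2}\ge(f_1+f_2)^n\nu$.
\end{enumerate}
\end{thm}

\subsection{Logarithmic Laplace transforms}
The first lemma is well known, and we include its short proof.

\begin{lem}\label{lc}
Let $f>0$ be a log-concave probability density on $\R^n$ with mean $0$ and covariance matrix $I$. Then $\max f\ge c$ and $f(\eta)\le Ce^{-c|\eta|}$.
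\end{lem}
\begin{proof}
The set $L=\{f\ge e^{-1}\sup f\}$ is closed and convex, with nonempty interior and finite volume. So it is compact, and $f$ has a maximum. By John's lemma, an affine change of variables transforms $f$ into a probability density $\tilde f$ that is maximal at $0$, and transforms $L$ into a set that contains a unit ball and has diameter at most $2n$. Then $\tilde f\ge\tilde f(0)/e$ on that ball, and log-concavity along rays gives $\tilde f(y)\le\tilde f(0)e^{1-|y|/(2n)}$. Hence $\tilde f(0)\simeq1$, the mean of $\tilde f$ is bounded by $C$, and its covariance lies between $cI$ and $CI$. Since $f$ has mean $0$ and covariance $I$, the change of variables and its inverse have coefficients bounded by $C$. The bounds for $\tilde f$ therefore pass to $f$.
\end{proof}

Let $w:\R^n\to\R$ be such that $w-\e|x|^2$ is convex for some $\e>0$. Its Legendre transform $w^*$ is finite and superlinear. For $h>0$, define
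\[
w_h(x)=h\log\int_{\R^n}e^{(x\cdot y-w^*(y))/h}\,dy,\qquad |z|_x^2=h^{-1}D^2w_h(x)z\cdot z.
\]

\begin{lem}[Regularization]\label{reg}
The functions $w_h$ are smooth, $D^2w_h>0$, and $w_h\to w$ locally uniformly as $h\to0$. There is $r=r(n)>0$ such that $|z|_x\le r$ implies
\begin{gather}
\tfrac12|\cdot|_x\le|\cdot|_{x+z}\le2|\cdot|_x,\label{r1}\\
w(x+z)-w(x)-Dw_h(x)\cdot z\le C(n)h.\label{r2}
\end{gather}
\end{lem}
\begin{proof}
Let $\pi_x$ be the probability measure with density proportional to $e^{(x\cdot y-w^*(y))/h}$. Differentiation under the integral sign shows that its mean is $a=Dw_h(x)$ and that its covariance is $hD^2w_h(x)$. In particular, $D^2w_h>0$. Next, $e^{w_h(x)}$ is the $L^{1/h}$ norm of the integrable function $y\mapsto e^{x\cdot y-w^*(y)}$, whose supremum is $e^{w(x)}$. So $w_h\to w$ pointwise, and by convexity locally uniformly.

Fix $x$. Let $A=(hD^2w_h(x))^{1/2}$ and $\zeta=Az/h$, so that $|\zeta|=|z|_x$. In the variable $\eta=A^{-1}(y-a)$, the measure $\pi_x$ has a density $f$ as in Lemma \ref{lc}, and $\pi_{x+z}$ has density proportional to $e^{\zeta\cdot\eta}f(\eta)$. For small $|\zeta|$, the exponential bound on $f$ shows that the moments of order at most two of $e^{\zeta\cdot\eta}f$ and of $f$ differ by at most $C|\zeta|$. Thus
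\[
hD^2w_h(x+z)=A\big(I+O(|\zeta|)\big)A,
\]
which gives \eqref{r1} if $r(n)$ is small. Finally, since $w=w^{**}$,
\[
e^{(w(x+z)-w(x)-a\cdot z)/h}=\frac{\sup_\eta e^{\zeta\cdot\eta}f(\eta)}{\sup_\eta f(\eta)}\le C.
\]
This is \eqref{r2}.
\end{proof}

\subsection{Mean value inequalities}
\begin{proof}[Proof of Theorem \ref{MV}]
(i) We may assume $|T|>0$. Both $|T|\mu_v(\frac12T)$ and $\Delta_Tv$ are unchanged by affine changes of variables and by adding affine functions to $v$. So we may assume that $T$ is a fixed regular simplex and $v\ge v(b_T)=0$. Then $0\le v\le(n+1)\Delta_Tv$ on $T$. Hence $\p v(\frac12T)$ lies in a ball of radius $C\Delta_Tv$, and (i) follows.

\medskip
(ii) By inner regularity, it suffices to show $\nu(K)\le C\mu_v(K)$ for compact $K\subset\Omega$. Choose an open convex set $\Omega'$ with $K\subset\Omega'\Subset\Omega$. Let $K^\delta$ be the closed $\delta$-neighborhood of $K$, with $\delta$ so small that $K^{2\delta}\subset\Omega'$. Extend $v|_{\Omega'}$ to a convex function $\tilde v:\R^n\to\R$, and put $w=\tilde v+\e|x|^2$. Then $g_\nu(T)\le\Delta_Tw$ for all $T\subset\Omega'$.

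\medskip\noindent
{\it Step 1: Mass of small ellipsoids.} Apply Lemma \ref{reg} to $w$, and let $B(x,t)=\{x+z:|z|_x<t\}$. Adding \eqref{r2} for $z$ and $-z$ gives $\e|z|^2\le Ch$ whenever $|z|_x\le r$. So, for small $h$, each $B(x,r)$ lies within distance $\delta$ of its center.

Let $x\in K^\delta$, and let $T$ be a simplex that is regular for the norm $|\cdot|_x$ and inscribed in $\p B(x,r)$. Then $T\subset\Omega'$, $b_T=x$, and $\frac12T\supset B(x,s)$ with $s=r/(2n)$. Averaging \eqref{r2} over the vertices gives $\Delta_Tw\le Ch$. Therefore $\nu(B(x,s))\,|B(x,s)|\le Ch^n$. Since $|B(x,s)|^2\det D^2w_h(x)=c(n)h^n$, this means
\begin{equation}\label{ell}
\frac{\nu(B(x,s))}{|B(x,s)|}\le C\det D^2w_h(x)\qquad(x\in K^\delta).
\end{equation}

\noindent
{\it Step 2: Averaging.} Let $x'\in K$ and $x\in B(x',s/2)$. Then $x\in K^\delta$. By \eqref{r1}, we have $x'\in B(x,s)$ and $|B(x,s)|\le4^n|B(x',s/2)|$. Fubini's theorem and \eqref{ell} now give
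\[
4^{-n}\nu(K)\le\int_K\int_{B(x',s/2)}\frac{dx}{|B(x,s)|}\,d\nu(x')
\le\int_{K^\delta}\frac{\nu(B(x,s))}{|B(x,s)|}\,dx\le C\mu_{w_h}(K^\delta),
\]
with $C=C(n)$. Let $h\to0$ and then $\e\to0$. As $K^\delta$ is compact, (F1) gives $\nu(K)\le C\mu_v(K^\delta)$. Letting $\delta\to0$ finishes the proof.
\end{proof}

\section{Comparison principle and the Dirichlet problem}\label{S3}
This section treats solvability in $\K$. We assume $p<n$ and put $\alpha=1-p/n>0$.

\subsection{A comparison principle for arbitrary measures}
\begin{lem}[Chain rule]\label{chain}
Let $v<0$ be convex in $\Omega$, and let $F$ be smooth, increasing and concave on $(0,\infty)$. Then $-F(|v|)$ is convex and $\mu_{-F(|v|)}\ge F'(|v|)^n\mu_v$.
\end{lem}
\begin{proof}
If $v$ is smooth, the Hessian of $-F(-v)$ is $F'D^2v-F''Dv\otimes Dv\ge F'D^2v$. The general case follows by local mollification and (F1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{CP}]
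If $p\le0$, then $\mu_u\le\mu_v$ on the open set $\{u<v\}\subset\Omega$. By (F2), this set is empty.

Let $0<p<n$, so that $0<\alpha<1$. For $\e>0$, put $F(t)=(t^\alpha+\e)^{1/\alpha}$. Its derivative
\[
F'(t)=(1+\e t^{-\alpha})^{\frac1\alpha-1}=\big(F(t)/t\big)^{p/n}
\]
is positive and decreasing. By Lemma \ref{chain}, $v_\e=-F(|v|)$ is convex and
\[
\mu_{v_\e}\ge\big(|v_\e|/|v|\big)^p\mu_v\ge|v_\e|^p\nu.
\]
Since $|v_\e|\ge\e^{1/\alpha}$, the number $A=\max_{\overline\Omega}|u|/|v_\e|$ is finite. We have
\[
\mu_u\le A^p|v_\e|^p\nu\le\mu_{A^{p/n}v_\e},
\]
so (F2) gives $|u|\le A^{p/n}|v_\e|$. Hence $A\le A^{p/n}$, that is, $A\le1$. Now let $\e\to0$.
\end{proof}

\begin{lem}[Truncated problems]\label{trunc}
There is a unique $u_m\in\K$ with $\mu_{u_m}=|u_m|^p\nu_m$. It belongs to $\E$, and $|u_m|$ is nondecreasing in $m$. If $\sup_m|u_m(x)|\to0$ as $\rho(x)\to0$, then $u_m$ converges uniformly to a solution $u\in\K$ of \eqref{eq}. This happens whenever there is a subsolution $v$, and then $u\ge v$.
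\end{lem}
\begin{proof}
Fix $x_0\in\Omega$, and let $\mathcal C$ be the set of convex functions $v\le0$ on $\Omega$ with $v(x_0)=-1$. By \eqref{conc}, its elements are negative and uniformly bounded. So $\mathcal C$ is a compact convex set for locally uniform convergence.

For $v\in\mathcal C$, let $Hv\in\K$ solve $\mu_{Hv}=|v|^p\nu_m$, as in (F3). If $v_k\to v$ in $\mathcal C$, then $|v_k|^p/|v|^p\to1$ uniformly on the support of $\nu_m$, and (F2) gives $Hv_k/Hv\to1$ uniformly. By the Schauder--Tychonoff theorem, $v\mapsto Hv/|Hv(x_0)|$ has a fixed point. As $p\ne n$, a multiple of it solves the truncated problem. Its energy is finite because $\nu_m$ has compact support.

Uniqueness, monotonicity in $m$, and the bound $u_m\ge v$ for any subsolution $v$ follow from Theorem \ref{CP}. If $\sup_m|u_m|$ tends to $0$ at the boundary, then $u=\lim u_m$ belongs to $\K$ by \eqref{conc}. The convergence is uniform by Dini's theorem, and $u$ solves \eqref{eq} by (F1).
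\end{proof}

\subsection{Potential estimates and solvability}
\begin{prop}\label{pot}
\leavevmode
\begin{enumerate}
\item[(i)] If $v\le0$ is convex in $\Omega$ and $\mu_v\ge\nu$, then $W_\nu\le C(n)|v|$.
\item[(ii)] Either $W_\nu\equiv\infty$, or $W_\nu$ is bounded and concave with $\mu_{-W_\nu}\ge c(n)\nu$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Take a tree of depth $N$ rooted at $x$. The sum $\sum_I(n+1)^{-|I|}\Delta_{T_I}v$ telescopes to $-v(x)$ plus the average of $v$ over the $(n+1)^N$ vertices of the last generation. It is therefore at most $|v(x)|$. Now apply Theorem \ref{MV} (i).

(ii) Let $T$ have vertices $x_0,\dots,x_n$. Any trees rooted at these vertices can be extended to a common depth by one-point simplices, and then attached to $T$. Hence
\begin{equation}\label{dpp}
W_\nu(b_T)\ge g_\nu(T)+\frac1{n+1}\sum_{i=0}^nW_\nu(x_i).
\end{equation}
The same holds for $W_{\nu_m}$, which is bounded by (F3) and part (i). Taking as vertices two points and $n-1$ copies of their midpoint, we see that $W_{\nu_m}$ is midpoint concave. Being bounded, it is concave.

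Each tree lies in a compact subset of $\Omega$, so $W_{\nu_m}$ increases to $W_\nu$. Thus $W_\nu$ is identically infinite, or bounded and concave. In the second case, \eqref{dpp} reads $g_\nu(T)\le\Delta_T(-W_\nu)$, and Theorem \ref{MV} (ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A} (i) and (ii)]
The uniqueness assertions follow from Theorem \ref{CP} and (F2).

\medskip\noindent
{\it Step 1: The case $p=0$.} If $w\in\K$ and $\mu_w=\nu$, then $W_\nu\le C|w|$ by Proposition \ref{pot} (i), so \eqref{W} holds. Conversely, assume \eqref{W}. By Proposition \ref{pot} (ii), $-CW_\nu$ is a subsolution. Lemma \ref{trunc} gives a solution $w$ with $|w|\le CW_\nu$.

Given $\varphi$, let $\tilde u_m$ have Monge--Amp\`ere measure $\nu_m$ and boundary values $\varphi$. By (F1) and (F2), the sequence $\tilde u_m$ is nonincreasing and $\tilde u_m\ge\varphi+w$. Its limit $\tilde u$ is convex and lies between two functions in $C(\overline\Omega)$ that equal $\varphi$ on $\p\Omega$. So $\tilde u\in C(\overline\Omega)$, $\mu_{\tilde u}=\nu$, and $\varphi-\tilde u\le|w|\le CW_\nu$.

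\medskip\noindent
{\it Step 2: Reduction to $p=0$.} Suppose $w\in\K$ and $\mu_w=\nu$. Put
\[
v=\|w\|_\infty^{\frac1\alpha-1}w\quad\text{if }0<p<n,\qquad v=-(\alpha|w|)^{1/\alpha}\quad\text{if }p<0.
\]
In the first case, $\mu_v=\|v\|_\infty^p\nu\ge|v|^p\nu$. In the second case, $F(t)=(\alpha t)^{1/\alpha}$ is concave with $F'=F^{p/n}$, so $\mu_v\ge|v|^p\nu$ by Lemma \ref{chain}. By Lemma \ref{trunc}, problem \eqref{eq} has a solution $u\ge v$, and $\|u\|_\infty^\alpha\le C\|w\|_\infty$.

Conversely, suppose $u\in\K$ solves \eqref{eq}. Put
\[
v=-|u|^\alpha/\alpha\quad\text{if }0<p<n,\qquad v=\|u\|_\infty^{\alpha-1}u\quad\text{if }p<0.
\]
Then $\mu_v\ge\nu$, by Lemma \ref{chain} in the first case and directly in the second. So there is $w\in\K$ with $\mu_w=\nu$ and $\|w\|_\infty\le C\|u\|_\infty^\alpha$. Together with Step 1, this proves (i).
\end{proof}

\section{Macbeath regions and Monge--Amp\`ere energies}\label{S4}
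Here we prove Theorem \ref{H} and Proposition \ref{Dini}.

\subsection{Macbeath regions and polar bodies}
Let $h_\Omega(y)=\sup_{x\in\Omega}x\cdot y$. For $x\in\Omega$, consider the polar body of $\Omega-x$, its volume, and an associated norm:
\[
P_x=\{y:\ h_\Omega(y)-x\cdot y\le1\},\qquad\kappa(x)=|P_x|,\qquad\|z\|_x=\max_{y\in P_x}|y\cdot z|.
\]
We have $\|z\|_x<1$ exactly when $x\pm z\in\Omega$. Thus $M(x)=\{x':\|x'-x\|_x<\frac12\}$. This set contains a ball of radius $\rho(x)/2$ and lies in a slab of width $\rho(x)$, so
\begin{equation}\label{Vrho}
c\rho^n\le V\le C(\diam\Omega)^{n-1}\rho.
\end{equation}

Suppose $\|x'-x\|_x\le r$ with $0<r<1$, and let $U\ge0$ be concave in $\Omega$. Then $t\mapsto U(x+t(x'-x))$ is nonnegative and concave for $|t|<1/r$, whence
\begin{equation}\label{har}
(1-r)U(x)\le U(x')\le(1+r)U(x).
\end{equation}
This applies to $\rho$, to $|v|$ for $v\in\K$, and to the affine functions $x\mapsto h_\Omega(y)-x\cdot y$. The last choice gives
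\begin{equation}\label{PP}
(1+r)^{-1}P_x\subset P_{x'}\subset(1-r)^{-1}P_x.
\end{equation}
It follows that $V$ is continuous, that $V\simeq V(x)$ on $M(x)$, and that $\theta_p$ is a locally bounded Borel function.

By \eqref{PP}, the set $\{x:x'\in M(x)\}$ contains $\{x:\|x-x'\|_{x'}<\frac13\}$ and is contained in $\{x:\|x-x'\|_{x'}<1\}$. Therefore
\begin{equation}\label{one}
\int_{\{x:\ x'\in M(x)\}}\frac{dx}{V(x)}\simeq1\qquad(x'\in\Omega).
\end{equation}
By Fubini's theorem and \eqref{har}, for every locally finite measure $\sigma$, every $p\in\R$ and every $v\in\K$,
\begin{equation}\label{avg}
\int_\Omega|v|^{p+1}d\sigma\simeq\int_\Omega|v(x)|^{p+1}\,\sigma(M(x))\,\frac{dx}{V(x)}.
\end{equation}

\begin{lem}[Unions of polar bodies]\label{union}
We have $\kappa\simeq1/V$. For every open set $O\subset\Omega$,
\[
\int_O\frac{dx}{V^2}\le C\,\Big|\bigcup_{x\in O}P_x\Big|.
\]
\end{lem}
\begin{proof}
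Let $\gamma(x)$ and $Q(x)$ be the averages of $y$ and of $y\otimes y$ over $P_x$. Then $\gamma(x)\in P_x$ and $\gamma\otimes\gamma\le Q$. Given $z$, choose $y_0\in P_x$ with $|y_0\cdot z|=\|z\|_x$. On the subset $\frac34y_0+\frac14P_x$ of $P_x$, we have $|y\cdot z|\ge\frac12\|z\|_x$. Hence
\[
4^{-n-1}\|z\|_x^2\le Q(x)z\cdot z\le\|z\|_x^2,\qquad\text{so}\qquad\det Q\simeq V^{-2}.
\]
The product $\kappa(x)V(x)$ is invariant under linear maps, so to estimate it we may assume $Q(x)=I$. Then $V(x)\simeq1$ and $P_x$ lies in a ball of radius $C$. Since $0\in P_x$, the width of $P_x$ is at least $1$ in every direction. Thus $\kappa(x)\simeq1$.

Next, differentiate the formula $\kappa(x)=\frac1n\int_{S^{n-1}}(h_\Omega(\xi)-x\cdot\xi)^{-n}d\xi$ and use polar coordinates. This gives
\[
D\kappa=(n+1)\kappa\gamma,\qquad D^2\kappa=(n+1)(n+2)\kappa Q.
\]
So $\gamma$ is the gradient of $\frac1{n+1}\log\kappa$, and
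\[
D\gamma=(n+2)Q-(n+1)\gamma\otimes\gamma\ge Q>0.
\]
Thus $\gamma$ is injective on the convex set $\Omega$, and $|\gamma(O)|\ge\int_O\det Q\,dx\ge c\int_OV^{-2}dx$. Since $\gamma(x)\in P_x$, the lemma follows.
\end{proof}

\begin{lem}[Two bounds for the Monge--Amp\`ere mass]\label{mass}
Let $v\in\K$, $x\in\Omega$ and $s,t>0$. Then
\begin{gather}
V(x)\,\mu_v(M(x))\le C|v(x)|^n,\label{up}\\
s^n\,\Big|\bigcup_{\{x':\,|v(x')|>s+t\}}P_{x'}\Big|\le\mu_v(\{|v|>t\}).\label{low}
\end{gather}
\end{lem}
\begin{proof}
Since $v\le0$, we have $\p v(x')\subset|v(x')|P_{x'}$. For $x'\in M(x)$, this set lies in $3|v(x)|P_x$, by \eqref{har} and \eqref{PP}. Hence $\mu_v(M(x))\le3^n|v(x)|^n\kappa(x)$, which gives \eqref{up}.

Let $|v(x')|>s+t$ and $y\in sP_{x'}$. The function $\xi\mapsto v(\xi)-y\cdot(\xi-x')$ is at least $-s-t$ where $|v|\le t$, and it is less than $-s-t$ at $x'$. Its minimum over $\overline\Omega$ is therefore attained in $\{|v|>t\}$. So $y\in\p v(\{|v|>t\})$, which gives \eqref{low}.
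\end{proof}

\subsection{The Hardy inequality and the Dini test}
\begin{proof}[Proof of Theorem \ref{H}]
Use \eqref{avg} with $p=0$ and $\sigma=\mu_v$, and then \eqref{up}. This gives $E(v)\le C\int_\Omega|v|^{n+1}V^{-2}dx$.

For the other two bounds, \eqref{low} with $s=t$ and Lemma \ref{union} give
\[
t^n\int_{\{|v|>2t\}}\frac{dx}{V^2}\le C\mu_v(\{|v|>t\}),\qquad
\frac{t^n}{V(x)}\le C\mu_v(\{|v|>t\})\quad\text{if }2t<|v(x)|.
\]
Integrate both in $t$, and use $E(v)=\int_0^\infty\mu_v(\{|v|>t\})\,dt$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Dini}]
If \eqref{W} holds, then $\nu=\mu_w$ with $w\in\K$, and $\theta_n\le C|w|^n$ by \eqref{up}. This proves the second assertion.

For the first, we use a level set iteration in the manner of Ko\l odziej \cite{Ko}. The hypothesis implies $\Theta_n<\infty$. Let $u_m\in\K$ solve $\mu_{u_m}=\nu_m$, and put $\psi(t)=\nu_m(\{|u_m|>t\})$. For $s,t>0$, consider the open sets
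\[
O=\{|u_m|>s+t\},\qquad O^*=\{x:M(x)\cap O\ne\emptyset\}.
\]
If $x\in O^*$, then $P_x\subset\frac32P_{x'}$ for some $x'\in O$, by \eqref{PP}. So Lemma \ref{union} and \eqref{low} give $\int_{O^*}V^{-2}dx\le Cs^{-n}\psi(t)$. Now apply \eqref{one}, split $O^*$ according to whether $\rho\le r$, and use \eqref{Vrho}. For every $r>0$,
\[
\psi(s+t)\le\nu(O)\le C\int_{O^*}\frac{\theta_n}{V^2}\,dx\le C_1\omega(r)s^{-n}\psi(t)+C_2r^{-2n},
\]
where $C_1=C_1(n)$ and $C_2=C(n)|\Omega|\Theta_n$.

For $j\ge1$, define numbers independent of $m$ by
\[
C_2r_j^{-2n}=2^{j-1},\qquad s_j^n=4C_1\omega(r_j)+2^{-j},\qquad t_j=\sum_{i\ge j}s_i.
\]
The $r_j$ decrease geometrically and $\omega$ is monotone. So the Dini condition shows that $t_j$ is finite and tends to $0$. By the estimate above, $\psi(t_{j+1})\le2^{j+1}$ implies $\psi(t_j)\le2^j$. Since $\psi$ is bounded, the inequality $\psi(t_j)\le2^j$ holds for large $j$, and hence for all $j$. Then \eqref{low} yields
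\[
|u_m(x)|\le t_j+C\big(2^jV(x)\big)^{1/n}\qquad\text{for all }j,\ m,\ x.
\]
By \eqref{Vrho}, $\sup_m|u_m|$ tends to $0$ at the boundary. Lemma \ref{trunc} gives a solution for $p=0$, so \eqref{W} holds.
\end{proof}

\section{Degenerate Monge--Amp\`ere equations in the energy class}\label{S5}
We now finish the proofs of Theorems \ref{A} and \ref{B}. Put $d\tau=dx/V$, and $f_v=|v|V^{-\frac1{n+1}}$ for $v\in\K$. In this notation, Theorem \ref{H} and \eqref{avg} read
\begin{equation}\label{dict}
E(v)\simeq\int_\Omega f_v^{n+1}d\tau,\qquad\sup_\Omega f_v^{n+1}\le CE(v),\qquad
\int_\Omega|v|^{p+1}d\nu\simeq\int_\Omega f_v^{p+1}\theta_p\,d\tau.
\end{equation}
By the middle estimate and \eqref{Vrho}, a sequence of bounded energy is uniformly bounded and uniformly small near $\p\Omega$. By convexity, it has a subsequence that converges uniformly on $\overline\Omega$.

\subsection{Subcritical equations}
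\begin{proof}[Proof of Theorem \ref{A} (iii) and (iv)]
{\it Step 1: Necessity.} Let $u\in\K$ solve \eqref{eq}. By \eqref{har} and \eqref{up}, we have $|u(x)|^p\nu(M(x))V(x)\le C|u(x)|^n$. Equivalently,
\begin{equation}\label{thf}
\theta_p\le Cf_u^{n-p}.
\end{equation}
Hence $J_p(\nu)\le CE(u)$ by \eqref{dict}.

\medskip\noindent
{\it Step 2: Sufficiency.} Assume $J_p(\nu)<\infty$. Let $u_m$ be as in Lemma \ref{trunc}, and let $\theta_{p,m}\le\theta_p$ be the function associated with $\nu_m$. Then
\[
E(u_m)=\int_\Omega|u_m|^{p+1}d\nu_m\le C\int_\Omega f_{u_m}^{p+1}\theta_{p,m}\,d\tau.
\]
If $p>-1$, H\"older's inequality bounds the right side by $CE(u_m)^{\frac{p+1}{n+1}}J_p(\nu)^{\frac{n-p}{n+1}}$. If $p\le-1$, then \eqref{thf} for $\nu_m$ bounds the integrand by $C\theta_{p,m}^{(n+1)/(n-p)}$. Since $E(u_m)$ is finite, both cases give $E(u_m)\le CJ_p(\nu)$.

Thus $|u_m|^{n+1}\le CJ_p(\nu)V$, and by Lemma \ref{trunc} the $u_m$ converge to a solution $u$. Monotone convergence in the first formula of \eqref{dict} gives $E(u)\le CJ_p(\nu)$. This proves (iii).

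\medskip\noindent
{\it Step 3: Variational characterization.} Let $p>-1$. By Theorem \ref{Le} (a) and uniqueness, $u_m$ is a minimizer for $\nu_m$. Therefore
\[
\lambda_p[\nu_m]=E(u_m)^{-\frac{n-p}{p+1}}\simeq J_p(\nu_m)^{-\frac{n-p}{p+1}}.
\]
By monotone convergence, $\lambda_p[\nu_m]$ decreases to $\lambda_p[\nu]$ and $J_p(\nu_m)$ increases to $J_p(\nu)$. This gives the estimate in (iv). If $J_p(\nu)<\infty$, then $E(u_m)=\int|u_m|^{p+1}d\nu_m$ increases to $\int|u|^{p+1}d\nu=E(u)$. So $\lambda_p[\nu]=E(u)^{-\frac{n-p}{p+1}}$, which is the Rayleigh quotient of $u$.
\end{proof}

\subsection{Supercritical equations and the eigenvalue problem}
\begin{proof}[Proof of Theorem \ref{B}]
Put
\[
S(\nu)=\sup_{v\in\E,\ E(v)\le1}\int_\Omega|v|^{p+1}d\nu=\lambda_p[\nu]^{-\frac{p+1}{n+1}}.
\]

(i) Since $p\ge n$, \eqref{dict} gives
\[
\int_\Omega|v|^{p+1}d\nu\le C\Theta_p\,\big(\sup_\Omega f_v\big)^{p-n}\int_\Omega f_v^{n+1}d\tau\le C\Theta_pE(v)^{\frac{p+1}{n+1}}.
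\]
Conversely, $\mu_{G_x}=\kappa(x)\delta_x$, so $E(G_x)=\kappa(x)\simeq1/V(x)$. Also $|G_x|\ge\frac12$ on $M(x)$, by \eqref{har}. Testing with a multiple of $G_x$ gives $\theta_p(x)\le CS(\nu)$. Hence $S(\nu)\simeq\Theta_p$.

\medskip
(ii) Apply \eqref{har} to $\rho$. It shows that $(\nu-\nu_m)(M(x))$ equals $\nu(M(x))$ if $\rho(x)\le\frac2{3m}$, and vanishes if $\rho(x)>\frac2m$. So part (i) for the measures $\nu-\nu_m$ gives
\begin{equation}\label{tail}
\lim_{m\to\infty}S(\nu-\nu_m)\simeq\Theta_p^\p.
\end{equation}
The left side is the limit in \eqref{vm}.

\medskip
(iii) The hypothesis gives $\Theta_p^\p<\infty$, and hence $\Theta_p<\infty$. If $\e_0(n,p)$ is small, then (i) and \eqref{tail} provide an integer $k$ with
\[
S(\nu-\nu_k)<S:=S(\nu)<\infty.
\]
The numbers $S_m=S(\nu_m)$ increase to $S$. By Theorem \ref{Le} (a), there are $v_m\in\E$ with
\[
E(v_m)=1,\qquad\int_\Omega|v_m|^{p+1}d\nu_m=S_m,\qquad\mu_{v_m}=S_m^{-1}|v_m|^p\nu_m.
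\]
A subsequence converges uniformly to a convex function $v$ that vanishes on $\p\Omega$. By (F1), $\mu_v=S^{-1}|v|^p\nu$. Passing to the limit in
\[
S_m\le\int_\Omega|v_m|^{p+1}d\nu_k+S(\nu-\nu_k),
\]
we find $v\not\equiv0$. By Fatou's lemma, $SE(v)=\int|v|^{p+1}d\nu\le S$, so $E(v)\le1$. Since $p\ge n$,
\[
\int_\Omega|v|^{p+1}d\nu=SE(v)\ge SE(v)^{\frac{p+1}{n+1}}.
\]
Thus $v$ is a minimizer. If $p>n$, a multiple of $v$ solves \eqref{eq} with $\lambda=1$. If $p=n$, the eigenvalue is $S^{-1}=\lambda_n[\nu]$, and uniqueness in $\E$ follows from Theorem \ref{Le} (c).

\medskip
(iv) By Theorem \ref{Le} (b), it suffices to find $v$ for each $\Lambda\in(0,\lambda_n[\nu])$. Fix $x_0\in\Omega$. Starting from $v_0=0$, use (F3) to define $v_k\in\E$ by
\[
\mu_{v_k}=\Lambda|v_{k-1}|^n\chi_{\{\rho>1/k\}}\nu+\delta_{x_0}.
\]
By (F2) and induction, $|v_k|$ is nondecreasing in $k$. Hence
\[
E(v_k)\le\Lambda\int_\Omega|v_k|^{n+1}d\nu+|v_k(x_0)|\le\frac{\Lambda}{\lambda_n[\nu]}E(v_k)+C\big(V(x_0)E(v_k)\big)^{\frac1{n+1}}.
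\]
So the energies are bounded, and $v_k$ converges uniformly to some $v\in\K$. It satisfies $\mu_v=\Lambda|v|^n\nu+\delta_{x_0}$.

\medskip
(v) By Proposition \ref{Dini}, $\Theta_n^\p=0$. Let $u\in\E$ be the eigenfunction from (iii), and let $w\in\K$ solve $\mu_w=\nu$. Suppose $v\in\K$ and $\mu_v=\lambda|v|^n\nu$. By (iv), $\lambda\le\lambda_n[\nu]$.

Choose $t>0$ with $\lambda^{1/n}t<1$. Put $K=\{w\le-t\}$ and $\tilde w=\max\{w,-t\}$. Then $K$ is a compact subset of $\Omega$, and $\mu_{\tilde w}\ge\chi_{\Omega\setminus K}\nu$. Scale $u$ so that $u\le v$ on $K$, and let $A=\max_{\overline\Omega}(u-v)\ge0$. Then $|v|\le|u|+A\chi_{\Omega\setminus K}$, so Theorem \ref{Le} (d) gives
\[
\mu_{u+\lambda^{1/n}A\tilde w}\ge\lambda\big(|u|+A\chi_{\Omega\setminus K}\big)^n\nu\ge\mu_v.
\]
By (F2), $u-v\le\lambda^{1/n}tA$. This forces $A=0$. Thus $|v|\le|u|$, and $v\in\E$ by Theorem \ref{H}. Part (iii) now shows that $v$ is a multiple of $u$.
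\end{proof}

\subsection{Examples of sharpness, instability and nonuniqueness}
\begin{exa}[Radial weights on the ball]\label{ball}
Let $\Omega=B_1(0)$. The region $M(x)$ has size about $\rho$ in the radial direction and about $\sqrt\rho$ in the others, so $V\simeq\rho^{(n+1)/2}$. For $\nu=\rho^{-a}dx$, the function $\theta_p$ is therefore comparable to $\rho^{\frac{n+p+2}2-a}$. Our results give the following.
\begin{enumerate}
\item[(i)] For $p<n$, problem \eqref{eq} is solvable in $\K$ exactly when $a<n+1$. It is solvable in $\E$ exactly when $a<\frac{np+2n+1}{n+1}$.
\item[(ii)] For $p\ge n$, we have $\lambda_p[\nu]>0$ exactly when $a\le\frac{n+p+2}2$. If this inequality is strict, a solution of \eqref{eq} attains the infimum.
\end{enumerate}
Now let $\nu=\omega_0(\rho)\rho^{-n-1}dx$, with $\omega_0$ positive and nondecreasing on $(0,1]$. Then $\omega(t)\le C\omega_0(3t/2)$ for small $t$. If $u\in\K$ and $\mu_u=\nu$, then $u$ is radial by uniqueness. For almost every small $t$,
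\[
|B_1|\,u'(1-t)^n=\nu(B_{1-t}(0))\ge c\,\omega_0(t)t^{-n}.
\]
Since $u$ is bounded, $\int_0^1\omega_0(t)^{1/n}\frac{dt}t<\infty$. So the Dini condition is also necessary for these measures.
\end{exa}

\begin{exa}[Instability under small displacements]\label{unstable}
Let $\Omega=\{x\in\R^2:x_1^2<x_2<1\}$ and $0<\eta<\frac12$. For $k\ge1$, put $z_k=(0,4^{-k})$ and $z_k'=(\eta2^{-k},4^{-k})$. Then $\|z_k'-z_k\|_{z_k}=\eta$. Let
\[
\nu=\sum_{k\ge1}\frac{8^k}k\,\delta_{z_k},\qquad\nu'=\sum_{k\ge1}\frac{8^k}k\,\delta_{z_k'}.
\]
We show that $W_\nu\equiv\infty$, while $\nu'$ satisfies \eqref{W} however small $\eta$ is.

\medskip
(i) If $W_\nu\not\equiv\infty$, Proposition \ref{pot} gives a bounded convex $v\le0$ with $\mu_v\ge\nu$. Let $\phi(t)=v(0,t)$. Every $y\in\p v(z_k)$ satisfies $|y_1|\le2^k\|v\|_\infty$ and $y_2\in\p\phi(4^{-k})$. Hence
\[
8^k/k\le2^{k+1}\|v\|_\infty\,\mu_\phi(\{4^{-k}\}).
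\]
It follows that $\int_{(0,1/2)}t\,d\mu_\phi=\infty$. This is impossible for a bounded convex function $\phi$ on $(0,1)$.

\medskip
(ii) Let $\beta_j=j^{-1/2}$ and fix an integer $k_0\ge2/\eta^2$. Call an affine function $\ell$ admissible if $\ell\le0$ in $\Omega$ and $\ell(z_j')\le-\beta_j$ for all $j\ge k_0$. Let $v$ be the supremum of all admissible functions. For $N\ge k_0$, the convex function $\sum_{j\le N}\beta_jG_{z_j'}-\beta_N$ satisfies the same constraints, so it lies below $v$. As $\beta_N\to0$, we get $v\in\K$.

Fix $k\ge k_0$ and put $X=2^kx_1$, $Y=4^kx_2$. Consider
\[
L=1+a(Y-1)-b(X/\eta-1),\qquad\eta^2/2\le a\le\eta^2,\quad 3a/2\le b\le2a.
\]
In $\Omega$ we have $Y>X^2$, so $L\ge1-b^2/(4a\eta^2)\ge0$. For $j\ge k_0$ and $t=2^{k-j}$,
\[
L(z_j')=1+a(t-1)(t+1-b/a).
\]
If $j\ge k$, this is at least $1\ge\beta_j/\beta_k$. If $j<k$, it is at least
\[
1+a(t-1)^2\ge1+(k-j)/k_0\ge k/j\ge\beta_j/\beta_k.
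\]
Thus $-\beta_kL$ is admissible. Since $L(z_k')=1$, it supports $v$ at $z_k'$. As $a$ and $b$ vary, its slopes $\beta_k(2^kb/\eta,-4^ka)$ fill a set of area $\frac3{16}\eta^38^k/k$. Hence a large multiple of $v+\sum_{k<k_0}G_{z_k'}$ is a subsolution for $\nu'$ with $p=0$. By Proposition \ref{pot} (i), $\nu'$ satisfies \eqref{W}.
\end{exa}

The last example shows that, in Theorem \ref{B} (v), condition \eqref{W} cannot be replaced by the existence of an eigenfunction in $\E$. It answers \cite[Question 6.17 (i)]{L} in the negative. It is a variant of the Hardy-type measure in \cite[Example 6.16]{L}.

\begin{exa}[Eigenfunctions of finite and infinite energy]
Let $\Omega=(-1,1)$ and $\nu=\frac3{16}\rho^{-2}dx+\frac32\delta_0$. Then $-\rho^{3/4}\in\E$ is an eigenfunction with eigenvalue $1$. For $0<\lambda<1$, the roots of $\beta(1-\beta)=3\lambda/16$ satisfy $0<\beta_-<\lambda/4$ and $3/4<\beta_+<1$. Choose $s\in(0,1)$ with $s\beta_-+(1-s)\beta_+=3\lambda/4$. Then
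\[
u=-s\rho^{\beta_-}-(1-s)\rho^{\beta_+}\in\K
\]
satisfies $u''=\frac{3\lambda}{16}|u|\rho^{-2}$ away from $0$, and $u'$ jumps by $\frac32\lambda|u(0)|$ at $0$. So $u$ is an eigenfunction with eigenvalue $\lambda$. Its energy is infinite because $\beta_-<\frac12$.
\end{exa}

We close with the case that our results leave open.

\begin{question}
Let $p\ge n$, and suppose that the hypothesis of Theorem \ref{B} (iii) fails. Which further properties of $\nu$ decide whether \eqref{eq} has a solution in $\K$?
\end{question}

\end{document}
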